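\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\h}{\mathfrak h}
\newcommand{\J}{\mathcal J}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\title[Dolbeault's inequality on projective spaces]{Dolbeault's inequality on the compact rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
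We prove that on $\mathbb{CP}^m$ and $\mathbb{HP}^m$, $m\ge2$, and on the Cayley plane, the critical Sobolev inequality holds with both constants optimal. Only constant functions are extremal. For real projective spaces this was Dolbeault's conjecture, recently proved by Wei, Yan and Ye, so the second best Sobolev constant is now known on every compact rank one symmetric space. The inequality follows from an optimal improvement of the L\'evy--Gromov inequality: each of these spaces has a strictly larger isoperimetric profile than the round sphere of the same volume.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge3$. Norms of functions on $M$ refer to the probability measure $d\sigma=dV/\Vol(M)$. Put
\[
 p=\frac{2n}{n-2},\qquad
 \gamma=\left(\frac{\Vol(\Sn)}{\Vol(M)}\right)^{1/n}.
\]
In an inequality $\|u\|_p^2\le\mathsf A\|\nabla u\|_2^2+\mathsf B\|u\|_2^2$, concentrating functions force $\mathsf A\ge4\gamma^{-2}/(n(n-2))$ \cite{Aubin}, and constant functions force $\mathsf B\ge1$. A basic problem of the $AB$ program \cite{DruetHebey} is to decide when the two bounds can be reached together.

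\medskip
\noindent\textbf{Question.}
On which manifolds does every $u\in H^1(M)$ satisfy
\begin{equation}\label{eq:main}
 \|u\|_p^2\le\frac{4\gamma^{-2}}{n(n-2)}\|\nabla u\|_2^2+\|u\|_2^2\,?
\end{equation}
\medskip

Hebey and Vaugon \cite{HebeyVaugon} showed that the optimal $\mathsf A$ is always admissible with some finite $\mathsf B$. Under a positive lower Ricci bound, Ilias \cite{Ilias} obtained $\mathsf B=1$ with an explicit $\mathsf A$, which is optimal only for the round sphere. On $\Sn$, \eqref{eq:main} is the classical sharp Sobolev inequality; see \cite{Beckner}.

On $\mathbb{RP}^n$ we have $\gamma^n=2$, and \eqref{eq:main} is the conjecture of Dolbeault \cite[Section~4]{Dolbeault} on antipodally even functions. Wei, Yan and Ye proved it in \cite{WYY}, and then replaced evenness by a zero-barycenter condition in \cite{WYY2}. Under that condition, Frank, Jin, Wang and Xiong \cite{FJWX} studied the optimal gradient coefficient for general Sobolev exponents. All these results concern the sphere and its antipodal quotient.

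Here we answer the question for the remaining compact rank one symmetric spaces. From now on
\[
 M=\K\mathbb P^m,\qquad \K\in\{\mathbb C,\mathbb H,\mathbb O\},\qquad m\ge2,
\]
with $m=2$ if $\K=\mathbb O$, and the sectional curvatures lie in $[1,4]$. Set
\[
 d=\dim_{\mathbb R}\K,\qquad n=dm,\qquad k=n-1,\qquad q=d-1,\qquad \ell=k-q.
\]
Then $\operatorname{Ric}=(k+3q)g$. The geodesic sphere of radius $r$ has area $\Vol(\mathbb S^k)\sin^kr\cos^qr$, and its principal curvatures are $2\cot2r$ and $\cot r$, with multiplicities $q$ and $\ell$. In particular,
\begin{equation}\label{eq:gamma}
 \gamma^n=\frac{2\sqrt\pi\,\Gamma(\frac{n+d}2)}{\Gamma(\frac d2)\,\Gamma(\frac{n+1}2)}.
\end{equation}

\begin{theorem}\label{thm:main}
Every real-valued $u\in H^1(\K\mathbb P^m)$ satisfies \eqref{eq:main}. Neither coefficient can be lowered, and constants are the only extremals.
\end{theorem}

For example, $\|u\|_4^2\le\frac{\sqrt3}8\|\nabla u\|_2^2+\|u\|_2^2$ on $\mathbb{CP}^2$. Together with \cite{WYY}, the theorem shows that the second best constant of \cite{DruetHebey} equals $\Vol(M)^{-2/n}$ on every compact rank one symmetric space of dimension at least three. We know of no earlier determination of this constant for $\K\ne\mathbb R$.

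Theorem~\ref{thm:main} is a consequence of a geometric statement. Let $\Per(E)$ be the perimeter of $E$ divided by the volume of the ambient manifold, and let $I_M(v)$ be the least value of $\Per(E)$ among sets with $\sigma(E)=v$.

\begin{theorem}\label{thm:profile}
For $0<v<1$,
\begin{equation}\label{eq:profile}
 I_{\K\mathbb P^m}(v)>\gamma\,I_{\Sn}(v).
\end{equation}
The factor $\gamma$ is optimal.
\end{theorem}

The right-hand side is the profile of the round sphere with the same volume as $M$. The L\'evy--Gromov inequality gives \eqref{eq:profile} only with $\gamma^2$ replaced by $1+3q/k$. On $\mathbb{CP}^m$ this is $1+3/k$, whereas $\gamma^2=1+(\log(4\pi m)+o(1))/k$.

The real case of \eqref{eq:profile} is \cite[Lemma~2.1]{WYY}. It is deduced there from Viana's classification \cite{Viana} of the isoperimetric regions of $\mathbb{RP}^n$. For the other projective spaces, the corresponding classification is a conjecture of Berger, Burago--Zalgaller and Ros \cite[Conjecture~1.1]{Viana}; see \cite{RamirezLuna} for a related conjecture on minimal hypersurfaces and \cite{Kalaj} for the noncompact duals. We do not prove this conjecture, and we use no case of it. Instead, we classify only those isoperimetric regions at which \eqref{eq:profile} could fail.

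The argument has three steps. If \eqref{eq:profile} fails, then $I_M$ touches $RI_{\Sn}$ from above for some $R\le\gamma$. As in \cite{BavardPansu,Bayle}, this gives a second-order condition on the boundary $\Sigma$ of an isoperimetric region. We keep that condition for all variations, including those that change the volume.

Next we realize $M$ as a set of Hermitian matrices. The average of the unit normal of $\Sigma$ is then a traceless Hermitian matrix. A Bochner-type formula and several moment inequalities show that this matrix has exactly one negative eigenvalue.

Finally, we test stability with matrix-valued functions modeled on those of do Carmo, Ritor\'e and Ros \cite{dCRR} and Viana \cite{Viana}. The standard embedding was also used for index estimates in \cite{ACS}. Correcting our test functions to have mean zero creates an error proportional to the mean curvature. This error has the favorable sign when there is only one negative eigenvalue. It follows that $\Sigma$ is a geodesic sphere, which a direct computation excludes.

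Section~\ref{sec:contact} sets up the contact problem. Section~\ref{sec:identities} contains the integral identities and the eigenvalue count, and Section~\ref{sec:rigidity} proves rigidity. The two theorems are proved in Section~\ref{sec:end}. The numerical estimates are in Lemmas~\ref{lem:A1} and~\ref{lem:A2}.

\section{The contact problem}\label{sec:contact}

We use the following standard facts.
\begin{enumerate}
\item Isoperimetric regions exist for every volume, the profile is continuous, and $I_M(v)/I_{\Sn}(v)\to\gamma$ as $v\to0$ \cite{BerardMeyer,Bayle}.
\item The boundary of an isoperimetric region is the union of a smooth hypersurface $\Sigma$ of constant mean curvature and a closed set of Hausdorff dimension at most $n-8$ \cite{Morgan}.
\item There are $\eta_j\in C_c^\infty(\Sigma)$ with $0\le\eta_j\le1$, $\eta_j\to1$ almost everywhere, and $\int_\Sigma|\nabla\eta_j|^2\to0$ \cite{MorganRitore}.
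\end{enumerate}

Let $N$ be the outer unit normal of $\Sigma$. We write $AX=\nabla_XN$ for the shape operator, $H=\tr A$, and $A_0$ for the traceless part of $A$. A bar denotes the average over $\Sigma$. Define
\[
 L=\Delta+|A|^2+k+3q,\qquad
 \J(f_1,f_2)=\overline{(|A|^2+k+3q)f_1f_2-\langle\nabla f_1,\nabla f_2\rangle}.
\]
For vector-valued functions we sum over components. Put
\[
 s=\sqrt{\frac q{2\ell}}<\frac23 .
\]
By Lemma~\ref{lem:A1},
\begin{equation}\label{eq:Lambda}
 k(\gamma^2-1)-3q\le s\ell .
\end{equation}

\begin{proposition}\label{prop:contact}
Suppose that \eqref{eq:profile} fails. Then there are $R\in(0,\gamma]$, $v\in(0,\frac12]$ and an isoperimetric region $E$ of volume $v$ such that
\begin{equation}\label{eq:contact}
 \Per(E)=RI_{\Sn}(v),\qquad H=RI_{\Sn}'(v)\ge0 .
\end{equation}
Its regular boundary $\Sigma$ is connected, and
\begin{equation}\label{eq:umbilic}
 \overline{|A_0|^2}\le k(R^2-1)-3q\le s\ell .
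\end{equation}
Every bounded smooth function $f$ with $\nabla f\in L^2(\Sigma)$ satisfies
\begin{equation}\label{eq:stable}
 \J(f,f)\le c\,\bar f^{\,2},\qquad
 c:=kR^2+\frac{H^2}k\le k+3q+s\ell+\frac{H^2}k .
\end{equation}
\end{proposition}

\begin{proof}
Both profiles are symmetric about $v=\frac12$. By (1), the ratio $I_M/I_{\Sn}$ attains its infimum $R\le\gamma$ at some $v\in(0,\frac12]$. Let $E$ be isoperimetric with this volume.

Given $f\in C_c^\infty(\Sigma)$, let $E_t$ be the image of $E$ under a flow with initial velocity $fN$ on $\Sigma$, supported away from the singular set. The function $\Per(E_t)-RI_{\Sn}(\sigma(E_t))$ has a minimum at $t=0$. Its first derivative gives \eqref{eq:contact}. At $t=0$ we also have
\[
 \frac d{dt}\sigma(E_t)=\Per(E)\bar f,\qquad
 \frac{d^2}{dt^2}\bigl(\Per(E_t)-H\sigma(E_t)\bigr)=-\Per(E)\J(f,f).
\]
Hence $\J(f,f)\le-R^2I_{\Sn}I_{\Sn}''\,\bar f^{\,2}$. The spherical profile satisfies $-I_{\Sn}I_{\Sn}''=k+(I_{\Sn}')^2/k$, so \eqref{eq:stable} holds for such $f$.

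Taking $f=\eta_j$ and using Fatou's lemma and \eqref{eq:Lambda}, we obtain \eqref{eq:umbilic}. In particular $A\in L^2$. Replacing $f$ by $\eta_jf$ now gives \eqref{eq:stable} in general. If $\Sigma$ were disconnected, a nonzero locally constant function of mean zero would violate \eqref{eq:stable}.
\end{proof}

We fix this region $E$ for the rest of the proof. Two consequences will be used repeatedly. First, by (3), a vector field on $\Sigma$ that is $O(1+|A|)$ and has integrable divergence satisfies the divergence theorem with no boundary term. Second, the form $c\bar f^{\,2}-\J(f,f)$ is nonnegative, so
\begin{equation}\label{eq:null}
 \bar f=0\ \text{ and }\ \J(f,f)=0\quad\Longrightarrow\quad Lf=0 .
\end{equation}

\section{Variational identities and moment estimates}\label{sec:identities}

\subsection{The matrix model}

Let $\h$ be the space of Hermitian $(m+1)\times(m+1)$ matrices over $\K$, with
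\[
 S\circ T=\tfrac12(ST+TS),\qquad \langle S,T\rangle=\tr(S\circ T).
\]
Then $M$ is the set of idempotents of trace one, with the metric $g=\frac12\langle\cdot,\cdot\rangle$. We recall the properties that we need; see \cite{FarautKoranyi,Harvey,Tai}.

Automorphisms of $(\h,\circ)$ are isometries of $M$ and act transitively on its unit tangent bundle. Every element of $\h$ can be diagonalized by an automorphism. Any prescribed column of a given element can be made real by an automorphism that fixes all diagonal matrices. For $\mathbb C$ and $\mathbb H$ one conjugates by a diagonal unitary matrix. For $\mathbb O$ one uses the transitivity of $\operatorname{Spin}(8)$ on $\mathbb S^7\times\mathbb S^7$.

The cone $\mathcal C=[0,\infty)\cdot M$ consists of the matrices $yy^*$, where the entries of $y\in\K^{m+1}$ lie in an associative subalgebra. Hence $\mathcal C$ is preserved by $S\mapsto\tau S\tau^T$ for every real matrix $\tau$. Any two elements of $\mathcal C$ have nonnegative scalar product.

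For $P\in M$ let $\h_0(P)=\{S:P\circ S=0\}$. The normal space of $M$ at $P$ is $\mathbb RP\oplus\h_0(P)$. Move $P$ to $\operatorname{diag}(1,0,\dots,0)$. Then $\h_0(P)$ is the lower $m\times m$ block, and tangent vectors are the matrices $\left(\begin{smallmatrix}0&X^*\\X&0\end{smallmatrix}\right)$, which we identify with columns $X\in\K^m$. Write
\[
 X\diamond Y=XY^*+YX^*\in\h_0(P).
\]
For $S\in\h_0(P)$, let $SX$ denote the matrix--column product. Then
\[
 2S\circ X=SX,\qquad 2X\circ Y=2g(X,Y)P+X\diamond Y,\qquad
 \langle S,X\diamond Y\rangle=2g(SX,Y).
\]
The second fundamental form of $M$ in $\h$ is
\[
 \II(X,Y)=-2g(X,Y)P+X\diamond Y .
\]
It is parallel, and so is $\diamond$. The Weingarten map of $S\in\h_0(P)$ is $X\mapsto SX$. Polarizing $(X\diamond X)X=2|X|^2X$ gives
\begin{equation}\label{eq:polar}
 \sum_{\rm cyclic}(X_1\diamond X_2)X_3=2\sum_{\rm cyclic}g(X_1,X_2)X_3 .
\end{equation}

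\subsection{Integral identities}

We regard the position $P$ and the normal $N$ as $\h$-valued functions on $\Sigma$. At a given point we may assume that $N$ is the first standard column of $\K^m$. Let
\[
 Q=NN^*=N^2-P\in M,\qquad P^\perp=I-P-Q .
\]
The tangent space splits as $T\Sigma=\V\oplus\D$, where $\V=N\operatorname{Im}\K$ and $\D$ consists of the columns with zero first entry. These spaces have dimensions $q$ and $\ell$. We denote the projections by $\Pi_\V$ and $\Pi_\D$. We have $X\diamond N=0$ for $X\in\V$, while
\[
 (X\diamond N)N=X,\qquad (X\diamond N)X=|X|^2N\qquad\text{for }X\in\D .
\]

Let $\{X_j\}$ be an orthonormal frame of $T\Sigma$ that is adapted to the splitting and parallel at the given point. Write
\[
 A=\begin{pmatrix}A_\V&W^T\\W&B\end{pmatrix},\qquad
 C=\frac12\sum_jX_j\diamond AX_j=\begin{pmatrix}a&w^*\\w&C'\end{pmatrix}\in\h_0(P).
\]
Here $a=\tr A_\V$ and $w=\sum_\iota W(N\iota)\,\bar\iota$, where $\iota$ runs over an orthonormal basis of $\operatorname{Im}\K$. Moreover, $|C'|^2$ is the real trace of $X\mapsto C'BX$ on $\D$, and the operator $X\mapsto C'X$ has Hilbert--Schmidt norm $\sqrt d\,|C'|$. By the Cauchy--Schwarz inequality,
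\begin{equation}\label{eq:CS}
 a^2\le q|A_\V|^2,\qquad |w|^2\le q|W|^2,\qquad |C'|^2\le d|B|^2 .
\end{equation}
Equality in the last estimate means that $B$ is multiplication by a Hermitian matrix.

\begin{lemma}
On $\Sigma$,
\begin{align}
 dQ(X)&=-\Pi_\V X+AX\diamond N,\label{eq:dQ}\\
 \Delta P&=-2kP+2qQ+2dP^\perp-HN,\label{eq:DP}\\
 LN&=4qN-2H(P+Q)+4C.\label{eq:LN}
\end{align}
\end{lemma}

\begin{proof}
We have $dN(X)=AX+X\diamond N$ and $dQ(X)=2N\circ dN(X)-X$, which gives \eqref{eq:dQ}. Formula \eqref{eq:DP} is $\Delta P=\sum_j\II(X_j,X_j)-HN$.

Since $H$ is constant and $M$ is Einstein, $\dv A=0$. Thus the divergence of the $\h$-valued form $X\mapsto AX$ is $-|A|^2N-2HP+2C$. Since $\diamond$ is parallel,
\begin{equation}\label{eq:perp}
 \sum_j\nabla^\perp_{X_j}(X_j\diamond N)=2C-2HQ .
\end{equation}
Hence the divergence of $X\mapsto X\diamond N$ is $2C-2HQ-\ell N$. Adding the two divergences gives $\Delta N$, and \eqref{eq:LN} follows because $k+3q-\ell=4q$.
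\end{proof}

The main quantity in the argument is the traceless matrix
\[
 Z=\tfrac12\bar N\in\h .
\]
If $\delta$ is a derivation of $\h$, then $K=\delta P$ is a Killing field. The divergence theorem on $E$ gives $\overline{g(K,N)}=0$. Applying $\delta$ to $P\circ Q=0$ shows that
\begin{equation}\label{eq:deltaQ}
 \delta Q=\Theta-QK\qquad\text{for some }\Theta\in\h_0(P).
\end{equation}

\begin{lemma}\label{lem:integral}
For every derivation $\delta$ of $\h$,
\begin{align}
 HZ&=dI-(k+d)\bar P-\bar Q,\label{eq:I1}\\
 \overline{N\circ LN}&=8q\bar Q-4HZ,\label{eq:I2}\\
 \overline{\langle\delta Q,C\rangle}&=0,\label{eq:I3}\\
 \overline{|A|^2}&\ge\ell+H\bar a/q.\label{eq:I4}
\end{align}
If equality holds in \eqref{eq:I4}, then $B$ is multiplication by a Hermitian matrix at every point.
\end{lemma}

For $\K=\mathbb C$, \eqref{eq:I4} is a form of Yano's integral formula \cite{Yano} for the Hopf vector field.

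\begin{proof}
The average of \eqref{eq:DP} is \eqref{eq:I1}.

By \eqref{eq:polar} and the symmetry of $A$, we have $\sum_j(X_j\diamond N)AX_j=HN-CN$. Together with \eqref{eq:perp}, this shows that the $\h$-valued form $X\mapsto\Pi_\D X=(X\diamond N)N$ has divergence
\[
 (2C-2HQ)N+(HN-CN)+\sum_j\II(X_j,\Pi_\D X_j)=CN-HN-2\ell P+2dP^\perp .
\]
Subtracting \eqref{eq:DP} and averaging, we get $\overline{CN}=2q(\bar Q-\bar P)$. By \eqref{eq:LN},
\[
 N\circ LN=4q(P+Q)-2HN+2CN,
\]
and \eqref{eq:I2} follows.

For \eqref{eq:I3}, take $\Theta$ from \eqref{eq:deltaQ}. The field $\Theta N$ is tangent to $\Sigma$, since $g(\Theta N,N)=\langle\delta Q,Q\rangle=0$. Put $S_j=X_j\diamond N$, which vanishes for $X_j\in\V$. Then
\[
 \dv(\Theta N)=\langle\Theta,C\rangle+\frac12\sum_{X_j\in\D}
 \bigl\langle\delta(dQ(X_j))+X_j\diamond QK,\;S_j\bigr\rangle .
\]
For $X_j\in\D$, \eqref{eq:dQ} gives $dQ(X_j)=\sum_iA_{ij}S_i$. Since $A$ is symmetric and $\delta$ is skew, the terms containing $dQ$ cancel. The other terms in the sum contribute $\ell\,g(K,N)$, which has average zero. This proves \eqref{eq:I3}.

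For \eqref{eq:I4}, let $\mathcal R$ be the curvature tensor of $M$, with $\mathcal R(X,Y,Y,X)$ the sectional curvature of an orthonormal pair. Consider the one-form $\theta(X)=\sum_i\mathcal R(X,AX_i,N,X_i)$. The tensor $\mathcal R$ is parallel, and $\mathcal R(\cdot,N,N,\cdot)=\mathrm{id}+3\Pi_\V$ on $T\Sigma$. Therefore
\[
 \dv\theta=c_0+(H^2+3Ha)-\bigl(|A|^2+3|\Pi_\V A|^2\bigr)
 +\sum_{i,j}\mathcal R(X_j,AX_i,AX_j,X_i),
\]
where $c_0=\sum_{i,j}\mathcal R(X_j,(\nabla_{X_j}A)X_i,N,X_i)$. By the antisymmetry of $\mathcal R$ and the Codazzi equation, $c_0$ is a quadratic expression in $\mathcal R(\cdot,\cdot,N,\cdot)$ alone. It is thus a constant depending only on $M$.

By the Gauss equation for $M\subset\h$, the last sum equals
\[
 2(|A|^2-H^2)+\frac12\sum_{i,j}\langle X_i\diamond X_j,AX_i\diamond AX_j\rangle-2|C|^2 .
\]
By \eqref{eq:polar}, the middle term here is $2|A|^2+H^2-|C|^2$. Consequently,
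\[
 \dv\theta=c_0+3\bigl(|B|^2+|W|^2+Ha-|C|^2\bigr).
\]
This formula holds on any hypersurface, and integrating it over a geodesic sphere gives $c_0=3\ell q$. Averaging over $\Sigma$ and using \eqref{eq:CS}, we obtain
\begin{align*}
 \ell q+H\bar a&=\overline{a^2+2|w|^2+|C'|^2-|B|^2-|W|^2}\\
 &\le\overline{q|A_\V|^2+(2q-1)|W|^2+q|B|^2}\le q\,\overline{|A|^2}.
\end{align*}
The statement about equality follows from the one for \eqref{eq:CS}.
\end{proof}

\subsection{The signature of the averaged normal}

\begin{lemma}\label{lem:H}
We have $H\ge(1-s)\sqrt{qk/s}$. In particular, $H>0$.
\end{lemma}

\begin{proof}
Put $\varepsilon=H/k-\bar a/q$. Separating the traces on $\V$ and $\D$ gives $\overline{|A_0|^2}\ge qk\varepsilon^2/\ell$. Also, \eqref{eq:I4} reads $\overline{|A_0|^2}\ge\ell-H\varepsilon$. By \eqref{eq:umbilic}, we get $|\varepsilon|\le\ell\sqrt{s/(qk)}$ and $H\varepsilon\ge(1-s)\ell$.
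\end{proof}

After an automorphism, assume that $Z=\operatorname{diag}(z_0,\dots,z_m)$. Let $e_0,\dots,e_m$ be the standard basis of $\mathbb R^{m+1}$, and put $x_i=\bar P_{ii}$ and $y_i=\bar Q_{ii}$. We use the real scalar product on $\K^{m+1}$. For $S,T\in\h$ and real vectors $\xi,\zeta$,
\begin{equation}\label{eq:sym}
 \langle S\xi,T\zeta\rangle+\langle S\zeta,T\xi\rangle=2\langle(S\circ T)\xi,\zeta\rangle .
\end{equation}

\begin{proposition}\label{prop:signature}
The matrix $Z$ is invertible and has exactly one negative eigenvalue.
\end{proposition}

\begin{proof}
Apply \eqref{eq:stable} to the components of $Ne_i$. By \eqref{eq:I2} and \eqref{eq:sym},
\begin{equation}\label{eq:row}
 \tfrac14\J(Ne_i,Ne_i)=2qy_i-Hz_i\le cz_i^2 .
\end{equation}
Suppose that $z_i=0$. Then $y_i=0$, and $LNe_i=0$ by \eqref{eq:null}. Since $P\circ LN=2qN-2HP$ and $H>0$, it follows that $x_i=0$. This contradicts \eqref{eq:I1}. Hence $Z$ is invertible. Being traceless, it has $j\ge1$ negative eigenvalues.

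Assume that $j\ge2$. Let $x$, $y$ and $z$ be the sums of $x_i$, $y_i$ and $|z_i|$ over the indices with $z_i<0$. For every $t$, the matrix $\cos^2t\,P+\sin t\cos t\,N+\sin^2t\,Q$ lies in $M$. Any partial sum of its diagonal entries therefore lies in $[0,1]$. After averaging, we see that
\[
 \begin{pmatrix}x_i&z_i\\z_i&y_i\end{pmatrix}\quad\text{and}\quad
 \begin{pmatrix}x&-z\\-z&y\end{pmatrix}
\]
have eigenvalues in $[0,1]$. Thus
\[
 z_i^2\le x_iy_i,\qquad 0\le x,y\le1,\qquad z\le\tfrac12,\qquad z^2\le x .
\]
For $z_i<0$, \eqref{eq:row} gives $c\ge H/|z_i|+2q/x_i$. Sum these inequalities and compare arithmetic and harmonic means. Sum also the corresponding diagonal entries of \eqref{eq:I1}. The results are
\begin{equation}\label{eq:moments}
 c\ge j\Bigl(\frac Hz+\frac{2q}x\Bigr),\qquad Hz=(k+d)x+y-jd .
\end{equation}

Let $h=H/\ell$. The first relation and the bound for $c$ in \eqref{eq:stable} give $2h/z\le1+s+h^2$. The second relation gives $Hz\le k+d+1-2d=\ell$. Hence $h^2\le1+s$, so $h<2$. From $z\le\frac12$ we also get $4h\le1+s+h^2$. Since $q=2s^2\ell$ and $k=(1+2s^2)\ell$, these bounds and Lemma~\ref{lem:H} yield
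\begin{equation}\label{eq:window}
 (1-s)\sqrt{2s(1+2s^2)}\le h\le2-\sqrt{3-s}.
\end{equation}
By Lemma~\ref{lem:A2}, this forces $s<\frac1{10}$, and then $h<\frac3{10}$. Using Lemma~\ref{lem:H} and $d\le2q$, we obtain
\begin{equation}\label{eq:small}
 \frac ck\le1+6s^2+s+h^2\le\frac54,\qquad
 \frac{dc}{H^2}\le\frac{2s}{(1-s)^2}\,\frac ck<\frac13 .
\end{equation}
On the other hand, \eqref{eq:moments} gives $j\le cz/H$, and therefore
\[
 (k+d)z^2\le(k+d)x\le Hz+jd\le Hz\Bigl(1+\frac{dc}{H^2}\Bigr).
\]
Since $cz\ge2H$, we conclude that $2(k+d)\le c(1+dc/H^2)$. By \eqref{eq:small}, the right-hand side is less than $\frac53k$. This contradiction shows that $j=1$.
\end{proof}

\section{Rigidity of the contact region}\label{sec:rigidity}

The goal of this section is the following classification.

\begin{theorem}\label{thm:ball}
The region $E$ of Proposition~\ref{prop:contact} is a geodesic ball.
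\end{theorem}

We test \eqref{eq:stable} with the columns of $U=P-Q$, corrected by columns of $N$. By \eqref{eq:dQ}, $dU(X)=X+\Pi_\V X-AX\diamond N$. Hence
\[
 |\nabla U|^2=2(\ell+4q)+2|B|^2+2|W|^2 .
\]
Since $|U|^2=2$ and $\ell+4q=k+3q$, we obtain
\begin{equation}\label{eq:JU}
 \sum_i\J(Ue_i,Ue_i)=\J(U,U)=2\,\overline{|A_\V|^2+|W|^2}.
\end{equation}

\subsection{The second variation of a corrected column}

We only use real vectors as coefficients, so that the computation remains valid over $\mathbb O$. Define
\[
 G=\begin{pmatrix}a^2&aw^*\\aw&ww^*\end{pmatrix}\in\h_0(P)\cap\mathcal C .
\]

\begin{lemma}\label{lem:column}
Let $\xi,\zeta\in\mathbb R^{m+1}$ and $\Phi=U\xi+N\zeta$. Then
\begin{equation}\label{eq:column}
 \J(\Phi,\Phi)=\J(U\xi,U\xi)
 +8\,\overline{q\langle Q\zeta,\zeta\rangle-\langle Q\zeta,C\xi\rangle}
 -4H\langle\bar U\xi+Z\zeta,\zeta\rangle .
\end{equation}
At every point of $\Sigma$,
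\begin{equation}\label{eq:cone}
 8\bigl(q\langle Q\zeta,\zeta\rangle-\langle Q\zeta,C\xi\rangle\bigr)\ge-\frac2q\langle G\xi,\xi\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Put $\delta_{\xi,\zeta}S=\zeta\xi^TS+S\xi\zeta^T$. Then
\[
 \langle\delta_{\xi,\zeta}S,T\rangle=2\langle S\xi,T\zeta\rangle .
\]
The map $\delta_{\xi,\zeta}$ is the derivative at $t=0$ of $S\mapsto\tau_tS\tau_t^T$ with $\tau_t=I+t\zeta\xi^T$. These maps preserve $\mathcal C$. So for $S\in M$, the matrix $\delta_{\xi,\zeta}S$ is tangent to $\mathcal C$ at $S$, and
\begin{equation}\label{eq:orth}
 \langle S\xi,T\zeta\rangle=0\qquad\text{for }S\in M,\ T\in\h_0(S).
\end{equation}
The difference $\delta=\delta_{\xi,\zeta}-\delta_{\zeta,\xi}$ is the commutator with a real skew matrix, and hence a derivation.

We have $Q,C\in\h_0(P)$ and $P\in\h_0(Q)$. Therefore \eqref{eq:LN}, \eqref{eq:sym} and \eqref{eq:orth} give
\[
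 \langle U\xi,(LN)\zeta\rangle=4q\langle U\xi,N\zeta\rangle-2H\langle U\xi,\zeta\rangle-4\langle Q\xi,C\zeta\rangle .
\]
Since $U\circ N=0$, \eqref{eq:sym} and \eqref{eq:deltaQ} show that
\[
 \langle U\xi,N\zeta\rangle=\tfrac14\langle\delta U,N\rangle=g(\delta P,N),
\]
which has average zero. By \eqref{eq:I3}, the functions $\langle Q\xi,C\zeta\rangle$ and $\langle Q\zeta,C\xi\rangle$ have the same average. Finally, \eqref{eq:I2} gives $\J(N\zeta,N\zeta)=\langle(8q\bar Q-4HZ)\zeta,\zeta\rangle$. Adding these terms proves \eqref{eq:column}.

To prove \eqref{eq:cone}, note that for every real $t$,
\[
 (I+t\xi\zeta^T)Q(I+t\xi\zeta^T)^T=Q+t\,\delta_{\zeta,\xi}Q+t^2\langle Q\zeta,\zeta\rangle\,\xi\xi^T\in\mathcal C .
\]
Take the scalar product with $G$. Since $G-aC\in\h_0(Q)$, \eqref{eq:orth} gives
\[
 a^2+2ta\langle Q\zeta,C\xi\rangle+t^2\langle Q\zeta,\zeta\rangle\langle G\xi,\xi\rangle\ge0 .
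\]
If $a\ne0$, it follows that $\langle Q\zeta,C\xi\rangle^2\le\langle Q\zeta,\zeta\rangle\langle G\xi,\xi\rangle$. This is an algebraic inequality in $(a,w)$, so it extends to $a=0$ by continuity. Young's inequality now gives \eqref{eq:cone}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ball}}

By Proposition~\ref{prop:signature}, we may assume that $z_0<0<z_1,\dots,z_m$.

\medskip
\noindent\emph{Step 1. The matrix $\bar U$ is a multiple of $Z$.}
Fix $i$. We claim that
\begin{equation}\label{eq:onecolumn}
 \J(Ue_i,Ue_i)-\frac2q\,\bar G_{ii}+H\sum_j\frac{|\bar U_{ji}|^2}{z_j}\le0 .
\end{equation}
By \eqref{eq:sym}, the first term is the $i$th diagonal entry of $\overline{U\circ LU}$. Thus each term is unchanged if we move $E$ by an automorphism that fixes all diagonal matrices. We may therefore assume that $\bar Ue_i$ is real.

Take $\xi=e_i$ and $\zeta=-\frac12Z^{-1}\bar Ue_i$. Then $\bar\Phi=\bar U\xi+2Z\zeta=0$, so $\J(\Phi,\Phi)\le0$ by \eqref{eq:stable}. The last term of \eqref{eq:column} equals $4H\langle Z\zeta,\zeta\rangle$, and Lemma~\ref{lem:column} gives \eqref{eq:onecolumn}.

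Now sum \eqref{eq:onecolumn} over $i$. By \eqref{eq:CS}, $\tr G=a^2+|w|^2\le q(|A_\V|^2+|W|^2)$. Using \eqref{eq:JU} and $H>0$, we find
\begin{equation}\label{eq:sign}
 \sum_i\frac{\bar U_{ii}^2}{z_i}+\sum_{i<j}\Bigl(\frac1{z_i}+\frac1{z_j}\Bigr)|\bar U_{ij}|^2\le0 .
\end{equation}
Since $|z_0|=z_1+\dots+z_m$ and $m\ge2$, every coefficient in the second sum is positive. Since $\tr\bar U=0$, the Cauchy--Schwarz inequality gives
\[
 \sum_{i\ge1}\frac{\bar U_{ii}^2}{z_i}\ge\frac{\bar U_{00}^2}{|z_0|}.
\]
Both sums in \eqref{eq:sign} therefore vanish, and the equality case gives $\bar U=-\alpha Z$ for some $\alpha\in\mathbb R$.

\medskip
\noindent\emph{Step 2. The principal curvatures.}
The function $\Psi=U+\frac\alpha2N$ has mean zero. Sum \eqref{eq:column} over $\xi=e_i$, with $\zeta=\frac\alpha2e_i$. Since $\langle Q,C\rangle=a$ and $\tr\bar U=\tr Z=0$, we obtain
\[
 0\ge\J(\Psi,\Psi)=2\,\overline{|A_\V-\alpha\,\mathrm{id}|^2+|W|^2}.
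\]
Hence $A_\V=\alpha\,\mathrm{id}$ and $W=0$. By \eqref{eq:stable}, each component $f$ of $\Psi$ has $\J(f,f)\le0$, and the sum is zero. Thus $L\Psi=0$ by \eqref{eq:null}.

By \eqref{eq:dQ}, $\langle\Delta Q,P\rangle=-\sum_j\langle dQ(X_j),X_j\rangle=2q$. Together with \eqref{eq:DP} and \eqref{eq:LN}, this gives
\[
 0=\langle L\Psi,P\rangle=|A|^2-\ell-H\alpha .
\]
So equality holds in \eqref{eq:I4}, and $B$ is multiplication by a Hermitian matrix.

Next let $S\in\h_0(P)\cap\h_0(Q)$ at a given point, and let $\hat S$ be the operator $X\mapsto SX$ on $\D$. The component of $\Delta Q$ normal to $M$ at $Q$ is $\sum_j\II(dQ(X_j),dQ(X_j))$. Hence \eqref{eq:dQ}--\eqref{eq:LN} give
\[
 \langle LP,S\rangle=2\tr\hat S,\qquad
 \langle LQ,S\rangle=2\tr(\hat SB^2),\qquad
 \langle LN,S\rangle=4\tr(\hat SB).
\]
It follows that $\tr\bigl(\hat S(\mathrm{id}+\alpha B-B^2)\bigr)=0$. The operator $\mathrm{id}+\alpha B-B^2$ is itself of the form $\hat S$. Therefore
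\begin{equation}\label{eq:B}
 B^2=\alpha B+\mathrm{id}.
\end{equation}

\medskip
\noindent\emph{Step 3. Identification of $E$.}
Suppose that $\K=\mathbb C$ or $\mathbb H$. Consider the preimage of $\Sigma$ under the Hopf map $\mathbb S^{n+q}\to M$, with position $\tilde x$, normal $\tilde N$ and shape operator $\tilde A$. For imaginary $\iota$,
\[
 \tilde A(\tilde x\iota)=\tilde N\iota,\qquad \tilde A(\tilde N\iota)=\tilde x\iota+\alpha\tilde N\iota,
\]
and $\tilde A$ agrees with $B$ on the horizontal lift of $\D$. By \eqref{eq:B}, $\tilde A^2=\alpha\tilde A+\mathrm{id}$. The preimage is thus connected and has two distinct constant principal curvatures. By Cartan's theorem \cite[Theorem~3.29]{CecilRyan}, it is an open part of a product of two spheres lying in orthogonal subspaces. These subspaces are invariant under the unit scalars. Hence $\Sigma$ is an open part of the boundary of a tube around a projective subspace.

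If $\K=\mathbb O$, then $B$ is a scalar, and it is constant by \eqref{eq:B}. Reversing $N$ if necessary, we have $B=\cot r\,\mathrm{id}$ and $\alpha=2\cot2r$ with $0<r<\pi/2$. By \eqref{eq:dQ}, the point
\[
 \cos^2r\,P-\sin r\cos r\,N+\sin^2r\,Q\in M
\]
is constant along $\Sigma$. Thus $\Sigma$ is an open part of a geodesic sphere.

In either case, $\Sigma$ is closed in the complement of the singular set, and that set is too small to disconnect the model hypersurface. So $E$ is one of the two regions bounded by this hypersurface. Both are tubes around subspaces $\K\mathbb P^i$. For such a tube, symmetry shows that $Z$ is a negative multiple of the identity on the block of size $i+1$ defining $\K\mathbb P^i$, and a positive multiple on the complementary block. Proposition~\ref{prop:signature} gives $i=0$, so $E$ is a ball. \qed

\begin{remark}
If $Z$ has two negative eigenvalues, the left-hand side of \eqref{eq:sign} can be negative. This is why the argument does not classify all isoperimetric regions.
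\end{remark}

\section{The inequalities, equality cases, and sharpness}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Suppose that \eqref{eq:profile} fails. By Theorem~\ref{thm:ball}, the region of Proposition~\ref{prop:contact} is a ball of some radius $r\in(0,\pi/2)$. With $\beta=q/k\in(0,1)$, we have
\[
 \frac Hk=\cot r-\beta\tan r,\qquad |A_0|^2=k\beta(1-\beta)\tan^2r .
\]
Thus \eqref{eq:umbilic} gives $R^2\ge1+3\beta+\beta(1-\beta)\tan^2r$. It follows that
\begin{equation}\label{eq:ball}
 \sin^2r\Bigl(R^2+\frac{H^2}{k^2}\Bigr)\ge1+\beta\tan^2r>(1+\tan^2r)^\beta=\cos^{-2\beta}r .
\end{equation}
Let $\vartheta$ be the radius of the spherical cap of volume $v$. Then
\[
 I_{\Sn}(v)=\frac{\Vol(\mathbb S^k)}{\Vol(\Sn)}\sin^k\vartheta,\qquad I_{\Sn}'(v)=k\cot\vartheta .
\]
Eliminating $\vartheta$ from \eqref{eq:contact}, we obtain
\[
 \gamma^n\sin^kr\cos^qr=R^n\Bigl(R^2+\frac{H^2}{k^2}\Bigr)^{-k/2}.
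\]
By \eqref{eq:ball}, this implies $R>\gamma$, a contradiction. The factor $\gamma$ is optimal because $I_M(v)/I_{\Sn}(v)\to\gamma$ as $v\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the rearrangement of B\'erard and Meyer \cite{BerardMeyer}, in the form given in the proof of \cite[Lemma~2.2]{WYY}. For $u\in H^1(M)$, let $u^\sharp$ be the decreasing rearrangement of $|u|$ on $(0,1)$. Let $u^*$ be the equimeasurable function on $\Sn$ whose superlevel sets are concentric caps. Then $u^\sharp$ is locally absolutely continuous, and
\[
 \|\nabla u\|_2^2\ge\int_0^1I_M^2\,|(u^\sharp)'|^2\,dv,\qquad
 \|\nabla u^*\|_2^2=\int_0^1I_{\Sn}^2\,|(u^\sharp)'|^2\,dv .
\]
Theorem~\ref{thm:profile} gives
\begin{equation}\label{eq:PS}
 \|\nabla u^*\|_2\le\gamma^{-1}\|\nabla u\|_2 ,
\end{equation}
and the inequality is strict unless $|u|$ is constant. Applying the sharp Sobolev inequality on $\Sn$ to $u^*$ proves \eqref{eq:main}.

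In the case of equality, $|u|$ is constant. Then $\|u\|_p=\|u\|_2$, which forces $\nabla u=0$. Conversely, constants give equality, so the coefficient of $\|u\|_2^2$ cannot be lowered. The gradient coefficient cannot be lowered by Aubin's concentration argument \cite{Aubin}.
\end{proof}

\begin{remark}
Inequality \eqref{eq:PS} transfers other spherical inequalities to $M$. For instance, Beckner's inequalities \cite{Beckner} give
\[
 \|u\|_r^2\le\|u\|_2^2+\frac{r-2}{n\gamma^2}\|\nabla u\|_2^2,\qquad 2<r\le p,
\]
and letting $r\to2$ gives a logarithmic Sobolev inequality. On $\mathbb{CP}^m$ we have $n\gamma^2=n+\log(4\pi m)+o(1)$, whereas the curvature bound alone yields $n+3+o(1)$. We claim optimality only for $r=p$.
\end{remark}

\appendix
\section{Coefficient estimates}

\begin{lemma}\label{lem:A1}
Let $\Lambda=k(\gamma^2-1)-3q$. Then $\Lambda\le\sqrt{\ell q/2}=s\ell$.
\end{lemma}

\begin{proof}
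For $m\le4$ we evaluate \eqref{eq:gamma} directly.
\begin{center}
\begin{tabular}{c|ccccccc}
\hline
$M$&$\mathbb{CP}^2$&$\mathbb{CP}^3$&$\mathbb{CP}^4$&$\mathbb{HP}^2$&$\mathbb{HP}^3$&$\mathbb{HP}^4$&$\mathbb{OP}^2$\\
\hline
$\gamma^n$ at most&$16/3$&$32/5$&$256/35$&$256/7$&$62.1$&$91.7$&$1681$\\
$\Lambda$ at most&$0.93$&$1.29$&$1.52$&$1.22$&$1.90$&$2.40$&$1.97$\\
$\ell q/2$&$1$&$2$&$3$&$6$&$12$&$18$&$28$\\
\hline
\end{tabular}
\end{center}

Now let $m\ge5$, so that $d\in\{2,4\}$. Put $t=\sqrt{m-1}\ge2$ and $\mu=3q+\sqrt{\ell q/2}$. Thus $\mu=3+t$ if $d=2$, and $\mu=9+\sqrt6\,t$ if $d=4$. We must show that $\log\gamma^n\le\frac n2\log(1+\mu/k)$.

Log-convexity gives $\Gamma(y+1)\le\sqrt{y+\frac12}\,\Gamma(y+\frac12)$. Hence \eqref{eq:gamma} yields
\[
 \log\gamma^n\le F(t):=\log(2\sqrt\pi)+\frac q2\log\Bigl(\frac n2+\frac d4\Bigr),\qquad n=d(1+t^2).
\]
From $\log(1+y)\ge2y/(2+y)$ we obtain
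\[
 \frac n2\log\Bigl(1+\frac\mu k\Bigr)\ge\frac{\mu/2}{1+(\mu-2)/(2n)}
 \ge F_1(t):=\frac\mu2-\frac{\mu(\mu-2)}{4n}.
\]
At $t=2$ we have $F<2.12<F_1$ for $d=2$, and $F<4.87<F_1$ for $d=4$. For $t\ge2$, both $\mu/\sqrt n$ and $(\mu-2)/\sqrt n$ are decreasing. Therefore
\[
 F_1'\ge\frac12>\frac{t}{t^2+3/2}=F'\quad(d=2),\qquad
 F_1'\ge\frac{\sqrt6}2>\frac{6t}{2t^2+3}=F'\quad(d=4).
\]
Thus $F<F_1$ for all $t\ge2$.
\end{proof}

\begin{lemma}\label{lem:A2}
If $s=\sqrt{q/(2\ell)}\ge\frac1{10}$, then
\[
 (1-s)\sqrt{2s(1+2s^2)}>2-\sqrt{3-s}.
\]
\end{lemma}

\begin{proof}
The function $(1-s)\sqrt{2s}-2+\sqrt{3-s}$ is concave, and it exceeds $0.08$ at $s=\frac1{10}$ and at $s=\frac12$. This covers $\frac1{10}\le s\le\frac12$. The only spaces with $s>\frac12$ are $\mathbb{HP}^2$ and $\mathbb{OP}^2$, for which $s^2=\frac38$ and $s^2=\frac7{16}$. In both cases the left-hand side exceeds $0.53$ and the right-hand side is less than $0.48$.
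\end{proof}

\end{document}
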